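\documentclass[12pt]{amsart}

\usepackage{amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title{On the exponent in Marton's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if $A$ is a finite non-empty subset of an Abelian group of exponent $m\geq 2$ and $|A+A| \leq K|A|$, then $A$ is covered by $(2K)^{O(\log m)}$ cosets of a subgroup of size at most $|A|$. The order $\log m$ is best possible, and replaces the $m^3$ of Gowers, Green, Manners and Tao.
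\end{abstract}

\maketitle

\section{Introduction}

In \cite{GGMT25} and \cite{GGMT24}, Gowers, Green, Manners and Tao proved a conjecture of Marton, first for groups of exponent $2$ and then for all Abelian groups of bounded exponent. Their bounds deteriorate with the exponent much faster than the known examples do. The purpose of this note is to close that gap. As Sanders \cite{San19} did to separate the Walsh and trigonometric systems, we use Pl{\"u}nnecke-type estimates for dilates to test small doubling against the way the integers act.

For subsets $A$ and $B$ of an Abelian group $G$, the \textbf{sumset} is $A+B:=\{a+b:a \in A, b \in B\}$, and the \textbf{dilate} of $A$ by a scalar $r$ is $r\cdot A:=\{r\cdot a: a \in A\}$. We say that $G$ has \textbf{exponent} $m$ if $m\cdot G=\{0\}$; we do not ask that $m$ be minimal.

Marton's conjecture, recorded by Ruzsa in \cite{Ruz99}, says that in such a group a set with $|A+A| \leq K|A|$ is covered by $(2K)^{C(m)}$ cosets of a subgroup no larger than $A$. We determine the order of growth of the best $C(m)$.
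\begin{theorem}\label{thm.main}
Suppose that $G$ is an Abelian group of exponent $m \geq 2$ and $A \subset G$ is finite and non-empty with $|A+A| \leq K|A|$. Then there is a subgroup $H$ with $|H| \leq |A|$ such that $A$ is covered by $(2K)^{O(\log m)}$ cosets of $H$.
\end{theorem}
Here and below implied constants are absolute unless a subscript says otherwise.

For $m=2$ the bound in \cite{GGMT25} is $2K^{12}$, which Liao \cite{Lia24} improved to $2K^9$. For general $m$ the bound in \cite{GGMT24} is $(2K)^{O(m^3)}$, and this is the best earlier bound we know of that is polynomial in $K$.

One can do better in $m$, at the expense of polynomiality in $K$, by specialising Freiman-type theorems for arbitrary Abelian groups. Quasi-polynomial bounds for these go back to Sanders \cite{San12}; see \cite{Fei26} and \cite{HKL26} for recent work on that approach. A theorem of Raghavan \cite{Rag25} gives $\exp(O_\epsilon(\log m \log^{1+\epsilon} 2K))$ cosets for every $\epsilon>0$. Theorem \ref{thm.main} is what the polynomial Freiman--Ruzsa conjecture for convex coset progressions would give in the same way, although we do not prove that conjecture.

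The logarithm in Theorem \ref{thm.main} cannot be replaced by a function of smaller order. Take $m \geq 256$, put $l:=\lfloor \sqrt{m}\rfloor$, and consider
\begin{equation*}
A:=\{1,\dots,l\}^d \subset (\Z/m\Z)^d,
\end{equation*}
for which we may take $K=2^d$. Given a subgroup $H$, let $h_i$ be the number of values taken by the $i$th coordinate on those elements of $H$ whose earlier coordinates vanish, so that $|H|=h_1\cdots h_d$. Choosing coordinates one at a time shows that a coset of $H$ has at most $\prod_i{\lceil lh_i/m\rceil}$ points in $A$. The $i$th factor is $1$ if $h_i \leq \sqrt{m}$, and otherwise it is at most $2\sqrt{h_i} \leq h_i^{3/4}$. So if $|H| \leq |A|$ then at least $|A|^{1/4}=K^{\frac{1}{4}\log_2 l}$ cosets are needed to cover $A$.

In this example some of the sets $A+r\cdot A$ are much larger than $A+A$. Our second theorem shows that this is the only reason for the power of $K$ to depend on $m$. Rings are taken to have an identity.
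\begin{theorem}\label{thm.mod}
Suppose that $R$ is a finite commutative ring; $G$ is an $R$-module; and $A \subset G$ is finite and non-empty with $|A+r\cdot A| \leq K|A|$ for all $r \in R$. Then there is a submodule $H$ with $|H| \leq K^{O(1)}|A|$ such that $A$ is covered by $K^{O(1)}$ cosets of $H$.
\end{theorem}
The constants do \emph{not} depend on $R$. In particular, approximate subspaces over a finite field are polynomially close to subspaces, uniformly in the field.

In \cite[\S2]{San19} the set of small doubling is part of a graph in a product group, and it is compared with its dilate by an integer that collapses one of the factors. Our product is $G \times G$, and we compare $A \times A$ with its images under the shears
\begin{equation*}
(x,y) \mapsto (x,y+r\cdot x) \text{ and } (x,y) \mapsto (x+r\cdot y,y),
\end{equation*}
each of which takes an axis to the graph of multiplication by $r$. Estimates for dilates say that the shears do not move $A \times A$ far. Over $\Z$ they generate an infinite group, but over $R$ they generate the finite group $\SL_2(R)$, and we may average over it.

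The surrounding framework is that of \cite{GGMT25}: we work with entropy, and try to improve a random variable by passing to sums and to fibres of sums. The symmetry takes the place of the `endgame' in \cite{GGMT25} and \cite{GGMT24}. We assume only the basic properties of Shannon entropy, so the argument also gives another proof of Marton's conjecture. Our absolute constants are very large, and for small $m$ the earlier bounds are far better.

\section{The entropic content of the main theorems}

All random variables take finitely many values. We write $\HH$ for entropy and $\II$ for mutual information. For random variables $X$ and $Y$ in an Abelian group put
\begin{equation*}
\rho(X;Y):=\HH(X+Y)-\HH(Y)=\II(X;X+Y) \geq 0,
\end{equation*}
where the right hand side is always computed using \emph{independent} copies. Thus $\rho(X;Y)$ depends only on the two distributions, and is unchanged by translating either of them. We also put $s(X):=\rho(-X;X)$ and
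\begin{equation}\label{eqn.delta}
\Delta(X,Y):=\rho(X;Y)+\rho(Y;X)=2\rho(X;Y)+\HH(Y)-\HH(X),
\end{equation}
which is twice the entropic Ruzsa distance between $X$ and $-Y$. When the group is a module over a finite ring $R$, the \textbf{dilation constant} of $X$ is
\begin{equation*}
D(X):=\max_{r \in R}{\rho(r\cdot X;X)}.
\end{equation*}
It dominates both $\rho(X;X)$ and $s(X)$. Writing $U_S$ for a random variable uniform on $S$, both theorems come from the following.
\begin{proposition}\label{prop.key}
Suppose that $R$ is a finite commutative ring; $G$ is a finite $R$-module; and $X$ is a random variable in $G$. Then there is a submodule $H$ with $\Delta(X,U_H)=O(D(X))$.
\end{proposition}
This is proved in \S\ref{sec.proof}. The rest of this section collects the inequalities needed there.
\begin{lemma}\label{lem.calc}
Suppose that $X$, $Y$ and $Z$ are independent random variables in an Abelian group; $\psi$ is a homomorphism on that group; and $T$ is jointly distributed with $X$. Then
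\begin{align}
\rho(\psi X;\psi Y) & \leq \rho(X;Y),\label{eqn.hom}\\
\rho(X;Y+Z) & \leq \rho(X;Y),\label{eqn.kv}\\
\rho(X+Y;Z) & \leq \rho(X;Z)+\rho(Y;Z),\label{eqn.sum}\\
\rho(X;Z) & \leq \rho(X;Y)+\rho(Y;Z),\label{eqn.tri}\\
\E_t{\rho((X|T=t);Y)} & \leq \rho(X;Y).\label{eqn.cond}
\end{align}
\end{lemma}
\begin{proof}
The first two are cases of the data processing inequality. Next,
\begin{equation*}
\rho(X;Z) \leq \rho(X+Y;Z)=\rho(X;Y+Z)+\rho(Y;Z),
\end{equation*}
and (\ref{eqn.kv}) bounds $\rho(X;Y+Z)$ by each of $\rho(X;Z)$ and $\rho(X;Y)$. This gives (\ref{eqn.sum}) and (\ref{eqn.tri}). The last is $\HH(X+Y|T) \leq \HH(X+Y)$, with $Y$ taken independent of $(X,T)$.
\end{proof}
It follows that $\rho$ is invariant under automorphisms, that $\Delta$ satisfies the triangle inequality, and that
\begin{equation}\label{eqn.sign}
\rho(X;X) \leq \rho(X;-X)+\rho(-X;X)=2s(X).
\end{equation}
\begin{lemma}\label{lem.fib}
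Suppose that $(X_1,X_2)$, $Y_1$ and $Y_2$ are independent, where $X_1$ and $X_2$ may depend on each other, and put $X:=X_1+X_2$ and $Y:=Y_1+Y_2$. Then
\begin{equation}\label{eqn.fib}
\rho(X;Y)+\E_{x,y}{\rho((X_1|X=x);(Y_1|Y=y))} \leq \rho(X_1;Y_1)+\rho(X_2;Y_2),
\end{equation}
and
\begin{equation}\label{eqn.dep}
\rho(X_1+X_2;Y_1) \leq \rho(X_1;Y_1)+\rho(X_2;Y_2)+\rho(Y_2;Y_1).
\end{equation}
\end{lemma}
\begin{proof}
Since $\HH(Y)+\HH(Y_1|Y)=\HH(Y_1)+\HH(Y_2)$, the first claim is equivalent to
\begin{equation*}
\HH(X+Y)+\HH(X_1+Y_1|X,Y) \leq \HH(X_1+Y_1)+\HH(X_2+Y_2).
\end{equation*}
The left hand side here is at most
\begin{equation*}
\HH(X+Y)+\HH(X_1+Y_1|X+Y)=\HH(X_1+Y_1,X_2+Y_2),
\end{equation*}
and entropy is subadditive. For the second claim note that
\begin{equation*}
\rho(X;Y_1) \leq \HH(X+Y)-\HH(Y_1)=\rho(X;Y)+\rho(Y_2;Y_1)
\end{equation*}
and apply the first.
\end{proof}
These lemmas are standard. Inequality (\ref{eqn.kv}) is the entropic form of Pl{\"u}nnecke's inequality and goes back to Kaimanovich and Vershik \cite{KV83}, while (\ref{eqn.fib}) is a form of the fibring inequality of \cite{GMT25} and \cite{GGMT25}.

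We shall need to average over symmetries while remembering which one was used. An \textbf{ensemble} $\cY$ on a finite Abelian group is a finitely supported probability measure on the set of distributions on that group. We call the distributions in its support \textbf{members}, and speak of them as random variables. A single random variable is an ensemble with one member, and homomorphisms act on ensembles member by member. We define
\begin{equation*}
\HH(\cY):=\E{\HH(Y)}, \quad s(\cY):=\E{s(Y)} \quad \text{and} \quad \rho(\cY;\cZ):=\E{\rho(Y;Z)},
\end{equation*}
where $Y$ and $Z$ are members chosen independently according to $\cY$ and $\cZ$. Then $\Delta$ and $D$ are defined from $\rho$ as before, and we put
\begin{equation*}
\sigma(\cY):=\rho(\cY;\cY).
\end{equation*}
Note that $s$ compares each member with itself, whereas $\sigma$ compares two independently chosen members. Lemma \ref{lem.calc} passes to ensembles by averaging. In particular, from $\rho(r\cdot \cZ;\cZ) \leq \rho(r\cdot \cZ;r\cdot \cY)+\rho(r\cdot \cY;\cY)+\rho(\cY;\cZ)$ and (\ref{eqn.hom}) we get
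\begin{equation}\label{eqn.lip}
D(\cZ) \leq D(\cY)+\Delta(\cY,\cZ).
\end{equation}

There are two operations on ensembles. For $n \in \N$, a member of the \textbf{sum} $n\cY$ is obtained by choosing $n$ members independently and convolving them. A member of the \textbf{fibre} $\cY^\flat$ is obtained by choosing two members $Y$ and $Y'$ independently, realising them as independent random variables, choosing $v$ according to the law of $Y+Y'$, and taking $(Y|Y+Y'=v)$. By the definition of $\sigma$ and the chain rule,
\begin{equation}\label{eqn.chain}
\HH(2\cY)=\HH(\cY)+\sigma(\cY) \text{ and } \HH(\cY^\flat)=\HH(\cY)-\sigma(\cY).
\end{equation}
\begin{lemma}\label{lem.moves}
Suppose that $\cY$ is an ensemble and $n \in \N$. Then
\begin{enumerate}
\item\label{it.dist} $\sigma(n\cY) \leq n\sigma(\cY)$, $\Delta(n\cY,\cY) \leq 2n\sigma(\cY)$ and $\Delta(\cY^\flat,\cY) \leq 3\sigma(\cY)$;
\item\label{it.super} $\sigma(2\cY)+\sigma(\cY^\flat) \leq 2\sigma(\cY)$;
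\item\label{it.self} $s(n\cY) \leq ns(\cY)$ and $s(\cY^\flat) \leq 6s(\cY)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (\ref{eqn.kv}) and (\ref{eqn.sum}) we have $\sigma(n\cY) \leq \rho(n\cY;\cY) \leq n\sigma(\cY)$, and by (\ref{eqn.cond}) we have $\rho(\cY^\flat;\cY) \leq \sigma(\cY)$. Since $\HH(n\cY) \geq \HH(\cY)$, the first part now follows from (\ref{eqn.delta}) and (\ref{eqn.chain}). The second part is (\ref{eqn.fib}) averaged over four independently chosen members.

For the third, (\ref{eqn.fib}) gives $s(Y+Y') \leq s(Y)+s(Y')$ whenever $Y$ and $Y'$ are independent, which deals with $n\cY$. Write $F_v:=(Y|Y+Y'=v)$, and choose $v$ and $w$ independently according to the law of $Y+Y'$. By (\ref{eqn.tri}), two uses of (\ref{eqn.fib}), and (\ref{eqn.sign}),
\begin{equation*}
\E_v{s(F_v)} \leq \E_{v,w}{\rho(-F_v;F_w)}+\E_{v,w}{\rho(F_w;F_v)} \leq 3(s(Y)+s(Y')).
\end{equation*}
It remains to average over $Y$ and $Y'$.
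\end{proof}

\section{Proof of Proposition \ref{prop.key}}\label{sec.proof}

Throughout this section $R$ is a finite commutative ring and $G$ is a finite $R$-module. We shall halve $D(X)$ while moving $X$ by $O(D(X))$. This is done in two stages: Proposition \ref{prop.first} makes $s$ small while increasing $D$ by at most an absolute factor, and Proposition \ref{prop.second} then uses the smallness of $s$ to reduce $D$.

We call an ensemble $\cY$ on $G^2$ \textbf{invariant} if $g\cY=\cY$ for all $g \in \SL_2(R)$. Its individual members need not have any symmetry. If $\cY$ is invariant then so are $n\cY$ and $\cY^\flat$. Write $\pi:G^2 \rightarrow G$ for the first coordinate. The second coordinate of an invariant ensemble also has ensemble $\pi\cY$, since $(x,y) \mapsto (y,-x)$ is in $\SL_2(R)$. Hence
\begin{equation*}
J(\cY):=2\HH(\pi\cY)-\HH(\cY)
\end{equation*}
is the average mutual information between the two coordinates, and so $J(\cY) \geq 0$.
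\begin{lemma}\label{lem.sym}
Suppose that $X$ is a random variable in $G$. Then there is an invariant ensemble $\cY$ with $s(\cY)=2s(X)$,
\begin{equation*}
\sigma(\cY) \leq 12D(X), \quad J(\cY) \leq 4D(X) \quad \text{and} \quad \Delta(X,\pi\cY) \leq 24D(X).
\end{equation*}
In the other direction, every invariant ensemble $\cY$ has $D(\pi\cY) \leq 3\sigma(\cY)$.
\end{lemma}
\begin{proof}
First, every $g \in \SL_2(R)$ is a product of four shears. Indeed, the entries $a$ and $c$ of its first column generate the unit ideal, and $R$ is a product of local rings, so $c+ta$ is a unit for some $t \in R$. Thus one row operation makes the lower entry of the first column a unit, a second makes the upper entry $1$, and a third makes the lower entry $0$. What is left is a shear.

Let $Y:=(X_1,X_2)$ be a pair of independent copies of $X$, and let $\cY$ be the ensemble of $gY$ with $g$ uniform on $\SL_2(R)$. This is invariant and has $s(\cY)=s(Y)=2s(X)$. If $u$ is a shear with parameter $r$, then by subadditivity of entropy and (\ref{eqn.sum}),
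\begin{equation*}
\rho(uY;Y) \leq \rho(X_1;X)+\rho(X_2+r\cdot X_1;X) \leq 3D(X).
\end{equation*}
By (\ref{eqn.tri}) and invariance under automorphisms, $\rho(gY;g'Y) \leq 12D(X)$ for all $g,g' \in \SL_2(R)$. This bounds $\sigma(\cY)$ and, by (\ref{eqn.hom}), also $\Delta(X,\pi\cY)$. For $a,b \in R$ we have
\begin{equation*}
\HH(a\cdot X_1+b\cdot X_2) \leq \HH(X)+\rho(a\cdot X_1+b\cdot X_2;X) \leq \HH(X)+2D(X),
\end{equation*}
while $\HH(\cY)=2\HH(X)$. This bounds $J(\cY)$.

Now let $\cY$ be any invariant ensemble. For a member $(Y_1,Y_2)$ and $r \in R$ write
\begin{equation*}
r\cdot Y_1=(r\cdot Y_1+Y_2)+(-Y_2).
\end{equation*}
Both $(r,1)$ and $(0,-1)$ are first rows of elements of $\SL_2(R)$, so each summand has ensemble $\pi\cY$. Averaging (\ref{eqn.dep}) gives $\rho(r\cdot \pi\cY;\pi\cY) \leq 3\sigma(\pi\cY) \leq 3\sigma(\cY)$.
\end{proof}
Invariance will supply pairs $(U,V)$ in which $V$ is nearly independent of both $U$ and $U+V$. The next lemma extracts small doubling from such a pair.
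\begin{lemma}\label{lem.walk}
Suppose that $U$ and $V$ are jointly distributed random variables in $G$; $\phi:=\II(U;V)+\II(U+V;V)$; and $L \in \N$ is a parameter. Then there is a random variable $T$, jointly distributed with $U$, such that $\HH(U|T) \geq \HH(V)-\phi$ and
\begin{equation*}
\E_t{s(U|T=t)} \leq \frac{\HH(U)-\HH(V)+\phi}{L}+2^L\phi.
\end{equation*}
\end{lemma}
\begin{proof}
Let $\dots,U_0,S_0,U_1,S_1,\dots$ be the Markov chain in which each of the pairs $(U_i,S_i)$ and $(U_{i+1},S_i)$ has the law of $(U,U+V)$. The chain $(U_i)_{i \in \Z}$ is stationary and reversible. For $k \in \N$ put $h(k):=\HH(U_k|U_0)$. By the Markov property,
\begin{equation}\label{eqn.range}
\HH(U) \geq h(k) \geq \HH(U_k|S_{k-1})=\HH(V|U+V) \geq \HH(V)-\phi.
\end{equation}

Let $B$ be the list of the $2k$ differences $S_0-U_0,S_0-U_1,\dots,S_{k-1}-U_{k-1},S_{k-1}-U_k$. Each has the law of $V$, so $\HH(B) \leq 2k\HH(V)$. Given $U_0$, the list and the path up to $U_k$ determine each other, so the chain rule gives
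\begin{equation*}
\HH(B|U_0)=k\HH(V|U)+k\HH(V|U+V)=2k\HH(V)-k\phi.
\end{equation*}
Hence $\II(B;U_0) \leq k\phi$. Since $U_k-U_0$ is a function of $B$, it follows that
\begin{equation}\label{eqn.incr}
\HH(U_k-U_0) \leq \HH(U_k-U_0|U_0)+k\phi=h(k)+k\phi \text{ for all } k \in \N.
\end{equation}

By (\ref{eqn.range}) and telescoping there is $k \in \{1,2,4,\dots,2^{L-1}\}$ with
\begin{equation*}
h(2k)-h(k) \leq (\HH(U)-\HH(V)+\phi)/L.
\end{equation*}
Given $U_0$, the variables $U_k$ and $U_{-k}$ are independent and identically distributed. By this, stationarity and (\ref{eqn.incr}),
\begin{align*}
\E_t{s(U_k|U_0=t)} & =\HH(U_k-U_{-k}|U_0)-h(k)\\
& \leq \HH(U_{2k}-U_0)-h(k) \leq h(2k)-h(k)+2k\phi.
\end{align*}
We give $(U,T)$ the law of $(U_k,U_0)$.
\end{proof}
The use of conditionally independent steps here is modelled on Tao's entropic Balog--Szemer{\'e}di--Gowers lemma \cite{Tao10}.
\begin{proposition}\label{prop.first}
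Suppose that $X$ is a random variable in $G$ and $\epsilon \in (0,1]$ is a parameter. Then there is a random variable $Z$ in $G$ with
\begin{equation*}
s(Z) \leq \epsilon D(X), \quad D(Z) \leq 300D(X) \quad \text{and} \quad \Delta(X,Z)=O_\epsilon(D(X)).
\end{equation*}
\end{proposition}
\begin{proof}
Write $D:=D(X)$. If $D=0$ we take $Z=X$, so assume that $D>0$. Put $L:=\lceil 204/\epsilon\rceil$ and $\eta:=2^{-L-1}\epsilon/6$. For an invariant ensemble $\cY$ define $\Psi(\cY):=\sigma(\cY)+J(\cY)$ and
\begin{equation*}
\Phi(\cY):=\E{\II(Y_1;Y_2+Y_2'|Y_1+Y_1')},
\end{equation*}
where $Y=(Y_1,Y_2)$ and $Y'=(Y_1',Y_2')$ are independently chosen members, realised as independent random variables. We have
\begin{align*}
\HH(\pi(2\cY))+\HH(\pi(\cY^\flat)) & =\E\left(\HH(Y_1+Y_1')+\HH(Y_1|Y_1+Y_1',Y_2+Y_2')\right)\\
& =\E\left(\HH(Y_1+Y_1')+\HH(Y_1|Y_1+Y_1')\right)-\Phi(\cY)\\
& =2\HH(\pi\cY)-\Phi(\cY).
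\end{align*}
With (\ref{eqn.chain}) this gives $J(2\cY)+J(\cY^\flat)=2J(\cY)-2\Phi(\cY)$, and so by Lemma \ref{lem.moves}(\ref{it.super}),
\begin{equation}\label{eqn.drop}
\min\{\Psi(2\cY),\Psi(\cY^\flat)\} \leq \Psi(\cY)-\Phi(\cY).
\end{equation}

Start with the ensemble from Lemma \ref{lem.sym}, which has $\Psi \leq 16D$. For as long as $\Phi>\eta D$, replace the current ensemble by one attaining the minimum in (\ref{eqn.drop}). Since $\Psi \geq 0$ this happens at most $16/\eta$ times. By Lemma \ref{lem.moves}(\ref{it.dist}), the value of $\Delta$ between consecutive ensembles is at most $64D$. We end with an invariant ensemble $\cY$ for which $\Phi(\cY) \leq \eta D$ and $\sigma(\cY) \leq 16D$. By (\ref{eqn.hom}) and Lemma \ref{lem.sym}, the ensemble $\cW:=\pi\cY$ has
\begin{equation}\label{eqn.w}
\sigma(\cW) \leq 16D, \quad D(\cW) \leq 48D \quad \text{and} \quad \Delta(X,\cW)=O_\epsilon(D).
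\end{equation}

Now let $u$ be the shear $(x,y) \mapsto (x,y+x)$. Since $\cY$ is invariant and the two members are chosen independently, we may replace $Y$ by $uY$ in the definition of $\Phi(\cY)$ while leaving $Y'$ alone. Therefore
\begin{equation}\label{eqn.shear}
\E{\II(Y_1;Y_2+Y_2'+Y_1|Y_1+Y_1')}=\Phi(\cY).
\end{equation}
Choose the members $Y$ and $Y'$, then choose $v$ according to the law of $Y_1+Y_1'$, and let $(U,V)$ be the pair $(Y_2+Y_2',Y_1)$ conditioned on $Y_1+Y_1'=v$. Let $\phi$ be as in Lemma \ref{lem.walk}. Averaging over these choices, (\ref{eqn.shear}) gives $\E\phi=2\Phi(\cY) \leq 2\eta D$, while (\ref{eqn.chain}) and (\ref{eqn.w}) give
\begin{equation*}
\E{\HH(U)} \leq \HH(2\cW) \leq \HH(\cW)+16D \text{ and } \E{\HH(V)}=\HH(\cW^\flat) \geq \HH(\cW)-16D.
\end{equation*}
Apply Lemma \ref{lem.walk} to each pair $(U,V)$, and let $\cZ$ be the ensemble of the variables $(U|T=t)$, where $Y$, $Y'$, $v$ and $t$ are all chosen at random. Then
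\begin{equation*}
s(\cZ) \leq \frac{34D}{L}+2^{L+1}\eta D \leq \frac{\epsilon D}{3} \text{ and } \HH(\cZ) \geq \HH(\cW)-18D.
\end{equation*}
The members of $\cZ$ arise by conditioning $Y_2+Y_2'$, so (\ref{eqn.cond}) and (\ref{eqn.sum}) give $\rho(\cZ;\cW) \leq \rho(2\cW;\cW) \leq 32D$. By (\ref{eqn.delta}) it follows that $\Delta(\cZ,\cW) \leq 82D$.

By Markov's inequality some member $Z$ of $\cZ$ has both $s(Z) \leq \epsilon D$ and $\Delta(Z,\cW) \leq 246D$. Then $D(Z) \leq 294D$ by (\ref{eqn.lip}) and (\ref{eqn.w}), and $\Delta(X,Z) \leq \Delta(X,\cW)+\Delta(\cW,Z)=O_\epsilon(D)$.
\end{proof}
Repeatedly passing from $\cY$ to $2\cY$ or $\cY^\flat$ is Ar{\i}kan's polarisation process \cite{Ari09}. The monotonicity of the entropy of one coordinate, which lies behind (\ref{eqn.drop}), is familiar from its two-user version \cite{STY13}.

If we symmetrise $Z$ we get an ensemble whose members each behave like a subgroup, but which may be far from one another. The next lemma brings them closer together.
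\begin{lemma}\label{lem.contract}
Suppose that $\cY$ is an invariant ensemble. Then there is an invariant ensemble $\cY'$ with
\begin{equation*}
\sigma(\cY') \leq \tfrac{40}{41}\sigma(\cY)+8s(\cY), \quad s(\cY') \leq 18s(\cY) \quad \text{and} \quad \Delta(\cY,\cY') \leq 16\sigma(\cY).
\end{equation*}
\end{lemma}
\begin{proof}
We first show that every invariant ensemble $\cW$ satisfies
\begin{equation}\label{eqn.modular}
\tfrac{1}{2}\sigma(\cW^\flat) \leq \rho(\cW^\flat;\cW) \leq 2\HH(2\cW)-\HH(\cW)-\HH(3\cW)+3s(\cW).
\end{equation}
For any random variable $F$ in $G^2$, applying (\ref{eqn.fib}) with $(X_1,X_2)=(F,-F)$ and averaging gives $\rho(F;\cW^\flat) \leq \rho(F;\cW)+\rho(-F;\cW)$. The last two terms are equal because $-\cW=\cW$. Averaging over the members $F$ of $\cW^\flat$ gives the first inequality.

For the second, fix members $W_1$, $W_2$ and $W_3$ of $\cW$ and a value $v$ of $W_2+W_3$. Let $F_v$ have the law of $(W_2|W_2+W_3=v)$, and take $F_v$, $W_1$, $W_2$ and $W_3$ to be independent. By (\ref{eqn.kv}) we have $\rho(W_2;F_v+W_1+W_3) \leq \rho(W_2;F_v+W_1)$. Rearranging, and using (\ref{eqn.kv}) twice more,
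\begin{align*}
\HH(F_v+W_1) & \leq \HH(F_v+W_1+W_2)+\HH(F_v+W_1+W_3)\\
& \qquad -\HH(F_v+W_1+W_2+W_3)\\
& \leq \HH(W_1+W_2)+\HH(W_1+W_3)-\HH(W_1+W_2+W_3)\\
& \qquad +\rho(F_v;W_2)+\rho(F_v;W_3).
\end{align*}
By (\ref{eqn.cond}) and (\ref{eqn.sign}) we have $\E_v{\rho(F_v;W_2)} \leq 2s(W_2)$. Since $F_v$ is a translate of $(-W_3|W_2+W_3=v)$, we also have $\E_v{\rho(F_v;W_3)} \leq s(W_3)$. Subtracting $\HH(W_1)$ and averaging completes the proof of (\ref{eqn.modular}).

Let $\cY'$ be whichever of
\begin{equation*}
\cY^\flat, \quad (2\cY)^\flat, \quad (3\cY)^\flat, \quad 4\cY \quad \text{and} \quad 8\cY
\end{equation*}
has the least value of $\sigma$, and call that value $\mu$. The bounds on $s(\cY')$ and $\Delta(\cY,\cY')$ follow from Lemma \ref{lem.moves}. Put $f(n):=\HH(n\cY)$ and $s:=s(\cY)$. The function $f$ is concave by (\ref{eqn.kv}), so
\begin{equation*}
\mu \leq f(8)-f(4) \text{ and } \mu \leq f(16)-f(8) \leq 8(f(9)-f(8)).
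\end{equation*}
On the other hand (\ref{eqn.modular}) with $\cW=n\cY$ gives
\begin{equation*}
f(3n) \leq 2f(2n)-f(n)-\tfrac{1}{2}\mu+3ns \text{ for } n \in \{1,2,3\}.
\end{equation*}
We use the cases $n=3$ and $n=2$; then $f(4) \leq 2f(3)-f(2)$; and then the case $n=1$, to get
\begin{align*}
\tfrac{9}{8}\mu \leq f(9)-f(4) & \leq 3f(4)-f(3)-2f(2)-\tfrac{3}{2}\mu+21s\\
& \leq 5(f(3)-f(2))-\tfrac{3}{2}\mu+21s\\
& \leq 5\sigma(\cY)-4\mu+36s.
\end{align*}
Thus $41\mu \leq 40\sigma(\cY)+288s$, which is enough.
\end{proof}
When the members of $\cW$ are uniform on subgroups, the second inequality in (\ref{eqn.modular}) comes from the inclusion $W_1+(W_2\cap W_3) \subset (W_1+W_2)\cap (W_1+W_3)$. The lemma is in the spirit of the theorems of Schlichting \cite{Sch80} and of Bergman and Lenstra \cite{BL89}, which find an invariant subgroup close to a uniformly commensurable family.
\begin{proposition}\label{prop.second}
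Suppose that $Z$ is a random variable in $G$ and $t \in \N$ is a parameter. Then there is a random variable $X'$ in $G$ with
\begin{equation*}
D(X') \leq 60\left(\tfrac{40}{41}\right)^tD(Z)+10\cdot 18^ts(Z) \text{ and } \Delta(Z,X')=O_t(D(Z)).
\end{equation*}
\end{proposition}
\begin{proof}
Let $\cY_0$ be the ensemble which Lemma \ref{lem.sym} associates with $Z$, and apply Lemma \ref{lem.contract} repeatedly to get $\cY_1,\dots,\cY_t$. By induction $s(\cY_i) \leq 2\cdot 18^is(Z)$ and
\begin{equation*}
\sigma(\cY_i) \leq 12\left(\tfrac{40}{41}\right)^iD(Z)+2\cdot 18^is(Z) \text{ for } 0 \leq i \leq t.
\end{equation*}
Since $s(Z) \leq D(Z)$ these quantities are all $O_t(D(Z))$, and so $\cW:=\pi\cY_t$ has $\Delta(Z,\cW)=O_t(D(Z))$. By averaging there is a member $X'$ of $\cW$ with
\begin{equation*}
\Delta(X',\cW) \leq \Delta(\cW,\cW) \leq 2\sigma(\cY_t).
\end{equation*}
The triangle inequality now bounds $\Delta(Z,X')$, and $D(X') \leq 5\sigma(\cY_t)$ by (\ref{eqn.lip}) and the last part of Lemma \ref{lem.sym}.
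\end{proof}
The two stages can be combined because the factor $300$ in Proposition \ref{prop.first} does not depend on $\epsilon$.
\begin{proof}[Proof of Proposition \ref{prop.key}]
Fix $t \in \N$ with $60\cdot 300\left(\frac{40}{41}\right)^t \leq \frac{1}{4}$, and then $\epsilon \in (0,1]$ with $10\cdot 18^t\epsilon \leq \frac{1}{4}$. Both are absolute constants. Starting with $X_0:=X$, apply Proposition \ref{prop.first} followed by Proposition \ref{prop.second} to pass from $X_i$ to a variable $X_{i+1}$ with
\begin{equation*}
D(X_{i+1}) \leq \tfrac{1}{2}D(X_i) \text{ and } \Delta(X_i,X_{i+1})=O(D(X_i)).
\end{equation*}
Summing a geometric series gives $\Delta(X,X_i)=O(D(X))$ uniformly in $i$. Since $G$ is finite, a subsequence converges in distribution to some $Y$. By continuity of entropy $D(Y)=0$ and $\Delta(X,Y)=O(D(X))$.

Let $Y'$ be an independent copy of $Y$. Since $\II(Y;Y+Y')=0$, the law of $y+Y'$ is the same for all $y$ in the support $S$ of $Y$. So the law of $Y$ is invariant under the subgroup $H$ generated by $S-S$, and hence $Y$ is uniform on a coset of $H$. For $r \in R$, the quantity $\rho(r\cdot Y;Y)=0$ is the entropy of the image of $r\cdot Y$ in $G/H$, so $r\cdot H \subset H$. Thus $H$ is a submodule, and $\Delta(X,U_H)=\Delta(X,Y)$.
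\end{proof}

\section{Proof of Theorems \ref{thm.main} \& \ref{thm.mod}}

We return from entropy to sets in the usual way, as in \cite{GMT25}.
\begin{lemma}\label{lem.cover}
Suppose that $G$ is a finite Abelian group; $A \subset G$ is non-empty with $|A+A| \leq K|A|$; and $H$ is a subgroup with $\Delta(U_A,U_H) \leq \log M$. Then $|H| \leq M|A|$ and $A$ meets at most $KM$ cosets of $H$.
\end{lemma}
\begin{proof}
We have $\log |H|-\log |A| \leq \rho(U_H;U_A) \leq \log M$. The image of $U_A$ in $G/H$ has entropy $\rho(U_A;U_H) \leq \log M$, so some coset of $H$ meets $A$ in a set $A'$ of size at least $|A|/M$. Pick one point $a \in A$ from each coset that meets $A$. The sets $a+A'$ are disjoint subsets of $A+A$, so there are at most $KM$ of them.
\end{proof}
\begin{proof}[Proof of Theorem \ref{thm.mod}]
Replacing $G$ by the submodule generated by $A$, we may assume that it is finite. The hypothesis gives $D(U_A) \leq \log K$. Apply Proposition \ref{prop.key} to $U_A$, and then Lemma \ref{lem.cover} with $M=K^{O(1)}$.
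\end{proof}
For Theorem \ref{thm.main} we need to control dilates by doubling. The inclusion $A+r\cdot A \subset (r+1)A$ used in \cite{San19}, with Pl{\"u}nnecke's inequality, would give the exponent $O(m)$. As is pointed out there, Bukh \cite{Buk08} has shown that the dependence on $r$ can be much improved. The next lemma is the entropic form of his estimate; a version also appears in \cite{GGMT24}.
\begin{lemma}\label{lem.bukh}
Suppose that $X$ is a random variable in an Abelian group and $r \in \N$. Then $\rho(r\cdot X;X) \leq (1+5\log_2r)\rho(X;X)$.
\end{lemma}
\begin{proof}
Put $a_r:=\rho(r\cdot X;X)$. Applying (\ref{eqn.dep}) to the pair $(r\cdot X,X)$ gives $a_{r+1} \leq a_r+2a_1$, and in particular $a_2 \leq 3a_1$. By (\ref{eqn.tri}) and (\ref{eqn.hom}),
\begin{equation*}
a_{2r} \leq \rho(2r\cdot X;2\cdot X)+a_2 \leq a_r+3a_1.
\end{equation*}
So both $a_{2r}$ and $a_{2r+1}$ are at most $a_r+5a_1$, and the lemma follows by induction.
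\end{proof}
\begin{proof}[Proof of Theorem \ref{thm.main}]
We may assume that $A$ generates $G$, which is then a finite module over $R:=\Z/m\Z$. Since $\rho(U_A;U_A) \leq \log K$, Lemma \ref{lem.bukh} gives $D(U_A) \leq (1+5\log_2 m)\log K$. By Proposition \ref{prop.key} and Lemma \ref{lem.cover} there are $M=K^{O(\log m)}$ and a subgroup $H_0$ with $|H_0| \leq M|A|$ such that $A$ meets at most $KM$ cosets of $H_0$.

If $|H_0| \leq |A|$ we take $H:=H_0$. Otherwise, since every composition factor of $H_0$ has order at most $m$, there is a subgroup $H$ of $H_0$ with $|A|/m<|H| \leq |A|$. Its index in $H_0$ is less than $mM$. In both cases $A$ is covered by at most $mKM^2=(2K)^{O(\log m)}$ cosets of $H$.
\end{proof}

\end{document}
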